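\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{subsec}[theorem]{}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\cor}{\operatorname{cor}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\der}{^{\rm ss}}

\title[$R$-equivalence on classical groups]{$R$-equivalence on classical groups in cohomological dimension two}
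\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 20G15; Secondary: 11E72, 14G05}
\keywords{$R$-equivalence, spinor groups, maximal tori, norm principle, flasque resolutions}

\begin{document}

\begin{abstract}
Let $k$ be a field of characteristic $0$ and cohomological dimension at most $2$. We prove that $R$-equivalence is trivial on every simply connected $k$-group of classical type, isotropic or not, as conjectured by Gille. We then compute $G(k)/R$ for every reductive $k$-group $G$ whose anisotropic kernel is classical. No relation between period and index is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a reductive group over a field $k$ and let $X$ be a homogeneous space of $G$. Two points of $X(k)$ can be compared in two ways: they may lie in one $G(k)$-orbit, or they may be linked by rational curves. Borovoi and Reichstein \cite{BR} studied the first relation for $X=G/T$, with $T$ a maximal torus. The passage from the first relation to the second is governed by the following group.

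\begin{definition}
Let $\cO_k$ be the ring of those $f\in k(u)$ that are regular at $0$ and $1$. A \emph{path} in $G$ is an element $\gamma\in G(\cO_k)$ with $\gamma(0)=1$. It is a \emph{loop} if also $\gamma(1)=1$. The endpoints $\gamma(1)$ of paths form a normal subgroup $RG(k)$ of $G(k)$. The quotient $G(k)/R$ is the \emph{group of $R$-equivalence classes}.
\end{definition}

Suppose that $\cd(k)\le2$ and that $G$ is semisimple and simply connected. Serre's Conjecture~II predicts that $H^1(k,G)=1$. A companion conjecture of Gille \cite[Conjecture 9.5.2]{Gi19} predicts that $G(k)/R=1$.

For isotropic groups the latter is the Kneser--Tits problem over $k$. It was solved by Gille \cite[Th\'eor\`eme 8.6]{Gi09} outside the Tits index $E_{7,1}^{66}$, and recently in general by \v{C}esnavi\v{c}ius \cite{Ce}. An appendix to \cite{Ce} by Bouthier and Scavia gives a second argument for that index. The conjecture is also known in types $A$ and $C$; see \ref{proof-main}. For anisotropic groups of type $D$ there are results when the underlying algebra is split \cite{CM01}, and when period equals index over the finite extensions of $k$ \cite[\S4]{CGP}. The last hypothesis forces the algebra to have index at most $2$, whereas every power of $2$ occurs over fields of cohomological dimension $2$. As far as we know, the general case has remained open.

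\begin{theorem}\label{thm:spin}
Let $k$ be a field of characteristic $0$ with $\cd_2(k)\le2$. Let $A$ be a central simple $k$-algebra of even degree $\ge4$ with an orthogonal involution $\sigma$. Then $\Spin(A,\sigma)(k)/R=1$.
\end{theorem}

Call a semisimple group \emph{classical} if its absolutely simple factors are of type $A$, $B$, $C$, or non-trialitarian $D$. The \emph{anisotropic kernel} of a reductive group is the derived group of a Levi subgroup of a minimal parabolic $k$-subgroup. By \cite{CT}, every reductive $G$ has a \emph{flasque resolution}
\[
1\to S\to H\to G\to1 .
\]
Here $S$ is a flasque torus and $H$ is \emph{quasi-trivial}: its derived group $H\der$ is simply connected and $H/H\der$ is a quasi-trivial torus.

\begin{maintheorem}\label{thm:main}
Let $k$ be a field of characteristic $0$ with $\cd(k)\le2$, and let $G$ be a reductive $k$-group whose anisotropic kernel is classical. Then every flasque resolution of $G$ induces an isomorphism
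\[
G(k)/R\;\cong\;H^1(k,S).
\]
In particular, $G(k)/R=1$ if $G$ is semisimple and simply connected.
\end{maintheorem}

When period equals index, this formula is due to Colliot-Th\'el\`ene, Gille, Parimala, Borovoi and Kunyavski\u\i; see \cite{CGP}, \cite{BK}, \cite[\S8]{CT}. The Main Theorem also covers the index $E_{7,1}^{66}$, whose anisotropic kernel has type $D_6$. We do not settle Gille's conjecture in positive characteristic, nor for anisotropic groups of type $E_6$, $E_7$, $E_8$. For trialitarian groups we prove only that $G(k)/R$ has exponent dividing $3$ (Proposition~\ref{prop:triality}).

Section~\ref{sec:red} reduces the Main Theorem to simply connected classical groups, along the lines of \cite{CGP} and \cite{BK}. Section~\ref{sec:transfer} constructs transfer maps on $R$-equivalence classes over an arbitrary field, by applying the norm principle of Gille and Merkurjev to a homotopy between paths. For spinor groups of quadratic forms, transfers are already implicit in the description by zero-cycles in \cite{CM01}. Section~\ref{sec:spin} uses the transfers to run an induction on the index of $A$. The inductive step is modelled on the arguments of Wang and Yanchevski\u\i\ for $SK_1$.

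\medskip
\noindent\emph{Notation.}
All fields have characteristic $0$, and reductive groups are connected. A group is \emph{rational} if it is rational as a variety. For a torus $P$ and a finite extension $k'/k$, we write $N=N_{k'/k}$ for the norm $P(B\otimes_kk')\to P(B)$, where $B$ is any $k$-algebra.

\section{First reductions}\label{sec:red}

\begin{lemma}\label{lem:basic}
Let $G$ be a reductive $k$-group.

(a) $RG(k)$ is Zariski dense in $G$.

(b) If $G$ is rational, then $RG(k)=G(k)$.

(c) If $M$ is a Levi subgroup of a parabolic $k$-subgroup of $G$, then $M(k)\to G(k)/R$ is surjective.
\end{lemma}

\begin{proof}
There is a dominant morphism $f\colon U\to G$ with $U$ open in an affine space. Restricting $f$ to lines shows that $f(x)^{-1}f(y)\in RG(k)$ for all $x,y\in U(k)$. This gives (a). If $f$ is an open immersion, then every element of $G(k)$ has this form, which gives (b). By (a), every class meets the big cell $V^-MV^+$. The unipotent radicals $V^\pm$ are affine spaces, which gives (c).
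\end{proof}

We shall use the following norm principle.

\begin{theorem}[Gille {\cite{Gi97}}, Merkurjev {\cite[Theorem 3.9]{Me96}}]\label{thm:GM}
Let $\Gamma$ be a reductive group over a field $F$, let $\varphi\colon\Gamma\to\Gamma/\Gamma\der$ be the projection, and let $F'/F$ be finite. Then
\[
N_{F'/F}\,\varphi\big(R\Gamma(F')\big)\subset\varphi\big(R\Gamma(F)\big).
\]
\end{theorem}

Cohomological dimension enters through the next lemma. Part (b) is a variant of Gille's results on norm groups (see \cite{Gi19}), and we include a proof.

\begin{lemma}\label{lem:norms}
(a) If $\cd_p(k)\le2$ and $\alpha\in\Br(k)$ is $p$-primary, then $k^*$ is generated by norms from finite splitting fields of $\alpha$.

(b) If $\cd(k)\le2$, $L$ is an \'etale $k$-algebra and $\alpha\in\Br(L)$, then $k^*$ is generated by norms from the finite extensions $k'/k$ with $\alpha_{L\otimes k'}=0$.
\end{lemma}

\begin{proof}
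(a) By the Merkurjev--Suslin theorem \cite[Theorem 24.8]{Su}, the reduced norm of the division algebra of class $\alpha$ is surjective. Every element of that algebra lies in a maximal subfield.

(b) Let $c\in k^*$. It suffices to show, for each prime $p$, that $c$ is a product of such norms over some finite extension of degree prime to $p$. So we may replace $k$ by the fixed field of a Sylow $p$-subgroup of its absolute Galois group. We use induction on the largest degree $d$ of a factor of $L$. Norms are transitive, so the factors can be treated one after another, and we may assume that $L$ is a field. The case $d=1$ is (a).

Let $d>1$, and choose $k\subset L_1\subset L$ with $L/L_1$ cyclic of degree $p$. The $\operatorname{Gal}(L/L_1)$-conjugates of $\alpha$ generate a finite $p$-group $\Phi$, and we use a second induction on $|\Phi|$. If $\Phi\ne0$, it contains an invariant class $\beta\ne0$. As $L/L_1$ is cyclic, $\beta$ comes from $\Br(L_1)$. By the first induction, $k^*$ is generated by norms from extensions $k'$ with $\beta_{L\otimes k'}=0$. Over such a $k'$, either $L\otimes k'$ is not a field and $d$ drops, or it is a field and $|\Phi|$ drops.
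\end{proof}

\begin{proposition}\label{prop:reduction}
Let $\cd(k)\le2$. Suppose that $G(k)/R=1$ for all simply connected classical $k$-groups $G$. Then Main Theorem~\ref{thm:main} holds over $k$.
\end{proposition}

\begin{proof}
By \cite[Th\'eor\`eme 8.1]{CT} there is an exact sequence of groups
\[
H(k)/R\to G(k)/R\to\ker\big[H^1(k,S)\to H^1(k,H)\big]\to1 .
\]
Let $M$ be a Levi subgroup of a minimal parabolic $k$-subgroup of $H$. Then $M\der$ is simply connected and classical. Put $P=M/M\der$ and let $\varphi\colon M\to P$ be the projection. The character lattice of $P$ is an extension of a lattice with a Galois-stable basis of fundamental weights by the character lattice of $H$. Extensions of permutation lattices split, so $P$ is quasi-trivial.

Serre's Conjecture II holds for classical groups \cite{BP}. Hence $H^1(k,M)=1$. The central torus $S$ lies in $M$, so $H^1(k,S)\to H^1(k,H)$ is trivial. By Lemma~\ref{lem:basic}(c), it remains to prove that $M(k)/R=1$. Since $M\der(k)/R=1$, it is enough to prove that $\varphi(RM(k))=P(k)$.

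Let $G_0$ be the quasi-split inner form of $M\der$, with center $Z$, and let $T_0$ be a maximal torus of a Borel subgroup of $G_0$. Both $T_0$ and $T_0/Z$ are quasi-trivial (see \cite{BR}). So for some \'etale $k$-algebra $L$ there are injections
\[
H^2(k',Z)\hookrightarrow H^2(k',T_0)=\Br(L\otimes k'),
\]
functorial in $k'/k$. The torus $P$ is a product of tori $R_{k_i/k}\Gm$. Applying Lemma~\ref{lem:norms}(b) over each $k_i$, we see that $P(k)$ is generated by the groups $N_{k'/k}P(k')$, where $k'$ runs over the finite extensions that kill the Tits class of $M\der$ in $H^2(k,Z)$.

Over such a $k'$, the group $M\der$ is a twist of $G_0$ by a $G_0$-torsor, so it is quasi-split by \cite{BP}. A maximal torus of a Borel subgroup of $M_{k'}$ is an extension of $P_{k'}$ by $(T_0)_{k'}$. It is therefore quasi-trivial and maps onto $P(k')$. Thus $\varphi(RM(k'))=P(k')$, and Theorem~\ref{thm:GM} finishes the proof.
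\end{proof}

\section{Transfers}\label{sec:transfer}

\begin{subsec}\label{setup}
In this section $k$ is arbitrary. We fix a reductive $k$-group $\Gamma$, put $G=\Gamma\der$ and $P=\Gamma/G$, and write $\varphi\colon\Gamma\to P$ for the projection. For a field $F\supset k$, set
\[
\cA(F)=\Gamma(F)/RG(F).
\]
The kernel of $\varphi\colon\cA(F)\to P(F)$ is $G(F)/R$. Two paths in $\Gamma$ with the same image in $P$ differ by a path in $G$, so their endpoints agree in $\cA(k)$.
\end{subsec}

\begin{lemma}\label{lem:lift}
Let $B$ be the semilocal ring of $\mathbb{A}^d_k$ at a finite set of $k$-points containing $0$, and let $k'/k$ be finite. For every $\gamma'\in\Gamma(B\otimes k')$ with $\gamma'(0)=1$, there is $\gamma\in\Gamma(B)$ with $\gamma(0)=1$ and $\varphi(\gamma)=N\varphi(\gamma')$.
\end{lemma}

\begin{proof}
Let $F=k(x_1,\dots,x_d)$ and $F'=F\otimes k'$. The path $u\mapsto\gamma'(ux)$ shows that $\gamma'\in R\Gamma(F')$. By Theorem~\ref{thm:GM}, the fiber of $\varphi$ over $N\varphi(\gamma')\in P(B)$ has an $F$-point. This fiber is a $G$-torsor over $B$. A generically trivial torsor under a reductive group over a regular semilocal domain containing an infinite field is trivial \cite[Theorem 1]{FP}. So the fiber has a $B$-point $\gamma$. Since $\gamma(0)\in G(k)$, we may replace $\gamma$ by $\gamma(0)^{-1}\gamma$.
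\end{proof}

The following lemma is the key step.

\begin{lemma}\label{lem:loop}
Let $k'/k$ be finite and let $\Gamma_1\to\Gamma_{k'}$ be a homomorphism from a rational reductive $k'$-group. Let $\ell$ be the image of a loop in $\Gamma_1$. If $\gamma$ is a path in $\Gamma$ with $\varphi(\gamma)=N\varphi(\ell)$, then $\gamma(1)\in RG(k)$.
\end{lemma}

\begin{proof}
After a translation, we may identify an open neighborhood $U$ of $1$ in $\Gamma_1$ with an open neighborhood of $0$ in an affine space. The given loop sends both closed points of $\operatorname{Spec}\cO_{k'}$ to $1$, so it lies in $U(\cO_{k'})$.

Let $B$ be the semilocal ring of the $(u,v)$-plane at the four points with $u,v\in\{0,1\}$. Multiply the coordinates of the loop by $v$. The result vanishes at these four points, so it lies in $U(B\otimes k')$. Its image $\Lambda\in\Gamma(B\otimes k')$ satisfies
\[
\Lambda(u,1)=\ell(u),\qquad \Lambda(u,0)=\Lambda(0,v)=\Lambda(1,v)=1 .
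\]
By Lemma~\ref{lem:lift} there is $\delta\in\Gamma(B)$ with $\delta(0,0)=1$ and $\varphi(\delta)=N\varphi(\Lambda)$. On each of the lines $v=0$, $u=0$ and $u=1$, the element $\delta$ takes values in $G$. Hence its values at all four points lie in $RG(k)$.

Now $\delta(0,1)^{-1}\delta(u,1)$ is a path in $\Gamma$ with image $N\varphi(\ell)$ and with endpoint in $RG(k)$. By \ref{setup}, the endpoint of $\gamma$ lies in $RG(k)$ too.
\end{proof}

\begin{proposition}\label{prop:cor}
Suppose that $\Gamma$ is rational. Then the groups $\cA(F)$ are abelian. For each finite extension $k'/k$ there is a unique homomorphism $\cor_{k'/k}\colon\cA(k')\to\cA(k)$ such that
\begin{equation}\label{eq:cor}
\cor_{k'/k}\gamma'(1)=\gamma(1)
\end{equation}
whenever $\gamma'$ and $\gamma$ are paths in $\Gamma_{k'}$ and $\Gamma$ with $\varphi(\gamma)=N\varphi(\gamma')$. Moreover:

(a) $\varphi\circ\cor=N\circ\varphi$, and $\cor(\res a)=a^{[k':k]}$ for $a\in\cA(k)$;

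(b) $\cor$ is transitive in towers and invariant under $\operatorname{Aut}(k'/k)$;

(c) $\cor$ commutes with the maps induced by homomorphisms between rational reductive $k$-groups.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basic}(b), every element of $\Gamma(F)$ is the endpoint of a path. The commutator of two paths is a path in $G$, so $\cA(F)$ is abelian.

Given $\gamma'$, a path $\gamma$ as in the statement exists by Lemma~\ref{lem:lift}. We must show that the class of $\gamma(1)$ depends only on the class of $\gamma'(1)$. Let $(\gamma_1',\gamma_1)$ and $(\gamma_2',\gamma_2)$ be two such pairs with $\gamma_1'(1)=\gamma_2'(1)$ in $\cA(k')$. Multiplying $\gamma_2'$ by a path in $G_{k'}$ does not change $\varphi(\gamma_2')$, so we may assume that $\ell=\gamma_1'^{-1}\gamma_2'$ is a loop. Lemma~\ref{lem:loop}, applied to $\gamma_1^{-1}\gamma_2$, gives $\gamma_1(1)=\gamma_2(1)$ in $\cA(k)$.

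Thus \eqref{eq:cor} defines a map. It is a homomorphism because paths can be multiplied. Assertions (a)--(c) follow from \eqref{eq:cor} and the corresponding properties of $N$. For example, if $\gamma'$ is defined over $k$, we can take $\gamma=\gamma'^{[k':k]}$.
\end{proof}

\section{Groups of type $D$}\label{sec:spin}

\begin{subsec}\label{clifford}
Let $(A,\sigma)$ be a central simple $k$-algebra of even degree $m\ge4$ with an orthogonal involution. We refer to \cite{KMRT} for these notions. Put $G=\Spin(A,\sigma)$, let $\mu_2$ be the kernel of $G\to\SO(A,\sigma)$, and let
\[
\Gamma=(G\times\Gm)/\mu_2
\]
be the special Clifford group. Then $P=\Gm$ and $\varphi(g,c)=c^2$. We call the elements of the central subgroup $\Gm\subset\Gamma$ \emph{scalars}. The group $\SO(A,\sigma)$ is rational by the Cayley transform, and $\Gamma$ is a $\Gm$-torsor over it. So $\Gamma$ is rational, and Proposition~\ref{prop:cor} applies.

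Theorem~\ref{thm:spin} asserts that $\varphi\colon\cA(k)\to k^*$ is injective. Call a finite extension $k'/k$ \emph{good} if $A_{k'}$ is split and $\sigma_{k'}$ is isotropic.
\end{subsec}

\begin{lemma}\label{lem:structure}
Let $k$ be arbitrary.

(a) For $a\in\cA(k)$, the element $a^2$ is the class of the scalar $\varphi(a)$.

(b) If $k'$ is good, then $\varphi\colon\cA(k')\to k'^*$ is bijective.

(c) For every $a\in\cA(k)$ there is an \'etale subalgebra $E=\prod_jE_j$ of $A$ of dimension $m$, with all the fields $E_j$ good, such that
\[
a=c\cdot\prod_j\cor_{E_j/k}(a_j)
\]
for some scalar $c\in k^*$ and some $a_j\in\cA(E_j)$.
\end{lemma}

\begin{proof}
(a) If $\gamma$ is a path ending at a representative of $a$, then $\gamma^2\varphi(\gamma)^{-1}$ is a path in $G$.

(b) Over $k'$ we have $G=\Spin(q)$, where $q$ is the orthogonal sum of a hyperbolic plane and a form $q_0$. Let $\lambda$ be the cocharacter of $\Gamma_{k'}$ that lifts the action $\operatorname{diag}(z,z^{-1})$ on this plane and satisfies $\varphi\circ\lambda=\mathrm{id}$. Its existence shows that $\varphi$ is surjective.

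The centralizer of $\lambda$ in $\Gamma_{k'}$ is the direct product of $\lambda(\Gm)$ and the special Clifford group of $q_0$. Hence the corresponding Levi subgroup of $G_{k'}$ is isomorphic to the special Clifford group of $q_0$, which is rational. By Lemma~\ref{lem:basic}, $G(k')/R=1$.

(c) By Lemma~\ref{lem:basic}(a), $a$ has a regular semisimple representative $t$. It lies in a maximal $k$-torus $T$ of $\Gamma$. Let $\overline T$ be the image of $T$ in $\SO(A,\sigma)$, and let $E$ be the centralizer of $\overline T$ in $A$. Then $E$ is \'etale of dimension $m$ and stable under $\sigma$, and
\[
\overline T(k)=\{z\in E: z\sigma(z)=1\}.
\]

The $k$-algebra homomorphisms $E\to\bar k$ correspond to the weights $\pm e_1,\dots,\pm e_{m/2}$ of $\overline T$ in the vector representation. The projection $E\to E_j$ singles out a weight $\varepsilon$ defined over $E_j$. Its weight space is an isotropic line, which defines an isotropic right ideal of $A_{E_j}$ of reduced dimension $1$. So $E_j$ is good. As in (b), the hyperbolic plane with weights $\pm\varepsilon$ gives a cocharacter $\lambda_j$ of $T_{E_j}$ with $\varphi\circ\lambda_j=\mathrm{id}$.

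For $z=(z_j)\in E^*$, put
\[
\psi(z)=\prod_jN_{E_j/k}\lambda_j(z_j)\in T(k).
\]
The image of $\psi(z)$ in $\overline T(k)$ is $z/\sigma(z)$. By Hilbert's Theorem 90, $t=c\,\psi(z)$ for some $z$ and some scalar $c$. Apply \eqref{eq:cor} to the path $\lambda_j(1+u(z_j-1))$ and to its norm, taken in $T$. This shows that the class of $N_{E_j/k}\lambda_j(z_j)$ is $\cor_{E_j/k}\lambda_j(z_j)$.
\end{proof}

\begin{lemma}\label{lem:generation}
Let $\cd_2(k)\le2$. Then $\varphi\colon\cA(k)\to k^*$ is surjective, and $\cA(k)$ is generated by the subgroups $\cor_{k'/k}\cA(k')$ with $k'$ good.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:norms}(a) first to $A$. Over each splitting field of $A$, apply it again to the quaternion algebra attached to a ternary subform of the quadratic form adjoint to $\sigma$. We find that $k^*$ is generated by norms from good fields. Surjectivity now follows from Lemma~\ref{lem:structure}(b) and Proposition~\ref{prop:cor}(a).

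Applying \eqref{eq:cor} to a path of scalars shows that the scalar $N_{k'/k}(c')$ is the transfer of the scalar $c'$. So every scalar is a product of transfers from good fields. The second assertion follows from Lemma~\ref{lem:structure}(c).
\end{proof}

\begin{lemma}\label{lem:corner}
Let $\cd_2(k)\le2$. Let $e\in A$ be an idempotent with $\sigma(e)=e$ such that $A'=eAe$ has even degree $\ge4$. If Theorem~\ref{thm:spin} holds for $(A',\sigma|_{A'})$, then it holds for $(A,\sigma)$.
\end{lemma}

\begin{proof}
Let $\Gamma'$, $\cA'$, $\varphi'$ be the objects attached to $A'$. The inclusion of special orthogonal groups lifts to a homomorphism $\iota\colon\Gamma'\to\Gamma$ with $\varphi\circ\iota=\varphi'$.

Let $k'$ be good for $(A,\sigma)$. Over $k'$, the map $\varphi$ is bijective by Lemma~\ref{lem:structure}(b), and $\varphi'$ is surjective by Lemma~\ref{lem:generation}. Hence $\iota\colon\cA'(k')\to\cA(k')$ is surjective. By Lemma~\ref{lem:generation} and Proposition~\ref{prop:cor}(c), $\iota\colon\cA'(k)\to\cA(k)$ is surjective too. So if $\varphi'$ is injective on $\cA'(k)$, then $\varphi$ is injective on $\cA(k)$.
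\end{proof}

\begin{subsec}{\em Proof of Theorem \ref{thm:spin}.}
We use induction on $\ind A$, for all fields with $\cd_2\le2$ at once. The involution $\sigma$ is adjoint to a diagonalizable hermitian form over the division algebra Brauer-equivalent to $A$. So idempotents as in Lemma~\ref{lem:corner} exist in every even degree between $4$ and $m$ that is divisible by $\ind A$.

If $\ind A\le2$, we may therefore assume that $m=4$. Then $G=R_{Z/k}\operatorname{SL}_1(Q)$ for a quaternion algebra $Q$ over a quadratic \'etale $k$-algebra $Z$. This group is rational, and we are done.

If $\ind A\ge4$, we may assume that $A$ is a division algebra. Let $g\in\cA(k)$ satisfy $\varphi(g)=1$. By Lemma~\ref{lem:structure}(a), $g^2=1$. By Proposition~\ref{prop:cor}(a), it thus suffices to show that $g$ becomes trivial over some extension of odd degree.

Take $E$ as in Lemma~\ref{lem:structure}(c). It is a maximal subfield of $A$, and its degree is a power of $2$. Replace $k$ by the fixed field of a Sylow $2$-subgroup in the Galois closure of $E/k$. Then $A$ remains a division algebra and $E$ now contains a quadratic extension $K$ of $k$. The proof of Lemma~\ref{lem:structure}(c) applies to the same torus over the new ground field, and gives
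\[
g=c\cdot\cor_{E/k}(a_1),\qquad c\in k^*,\quad a_1\in\cA(E).
\]
By Lemma~\ref{lem:generation}, $c=\varphi(a)$ for some $a\in\cA(k)$. By Lemma~\ref{lem:structure}(a), the class of the scalar $c$ is $a^2=\cor_{K/k}(\res a)$. Hence
\[
g=\cor_{K/k}(b),\qquad\text{where } b=\res(a)\cdot\cor_{E/K}(a_1)\in\cA(K).
\]

Let $\tau$ generate $\operatorname{Gal}(K/k)$. We have $N_{K/k}\varphi(b)=\varphi(g)=1$, so $\varphi(b)=y/\tau(y)$ for some $y\in K^*$. By Lemma~\ref{lem:generation}, $y=\varphi(b_0)$ for some $b_0\in\cA(K)$. Since $K\subset A$, we have $\ind A_K<\ind A$. By induction, $\varphi$ is injective on $\cA(K)$, and so $b=b_0/\tau(b_0)$. Proposition~\ref{prop:cor}(b) now gives $g=1$.
\qed
\end{subsec}

\section{Classical and trialitarian groups}

\begin{subsec}\label{proof-main}{\em Proof of Main Theorem \ref{thm:main}.}
By Proposition~\ref{prop:reduction}, it suffices to show that $G(k)/R=1$ when $G$ is simply connected and classical. The formation of $G(k)/R$ commutes with products and Weil restrictions, so we may assume that $G$ is absolutely simple.

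In type $A$, the group $G(k)/R$ is the reduced Whitehead group or the reduced unitary Whitehead group of the underlying algebra; see \cite{CM98}. These groups vanish when $\cd(k)\le2$ by theorems of Yanchevski\u\i; see \cite[\S8]{Gi09}. Groups of type $C$ are rational by the Cayley transform. Type $D$ is Theorem~\ref{thm:spin}.

In type $B$, we have $G=\Spin(q)$ with $\dim q\ge5$ odd. Every class contains a regular semisimple element $g$. The zero weight space of the maximal torus containing $g$ is spanned by an anisotropic vector $v$. Hence $g\in\Spin(v^\perp)(k)$, and Theorem~\ref{thm:spin} applies.

Finally, if $G$ is simply connected, then $S=1$ gives a flasque resolution.
\qed
\end{subsec}

We return to the homogeneous spaces considered in \cite{BR}.

\begin{corollary}
Let $\cd(k)\le2$, let $G$ be a simply connected classical $k$-group, and let $X=G/T$ for a maximal $k$-torus $T$. Then each $G(k)$-orbit in $X(k)$ lies in one $R$-equivalence class, and $X(k)/R$ is a quotient of $H^1(k,T)$.
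\end{corollary}

\begin{proof}
The first assertion follows from $G(k)=RG(k)$. The orbits are in bijection with $\ker[H^1(k,T)\to H^1(k,G)]$, and $H^1(k,G)=1$ by \cite{BP}.
\end{proof}

Lemma~\ref{lem:loop} does not require $\Gamma$ itself to be rational. This gives a partial result for triality.

\begin{proposition}\label{prop:triality}
Let $\cd_2(k)\le2$, and let $G$ be a simply connected $k$-group of type ${}^3D_4$ or ${}^6D_4$. Then $G(k)/R$ has exponent dividing $3$. It is trivial if moreover $\cd_3(k)\le1$.
\end{proposition}

\begin{proof}
Embed the center $Z$ of $G$ in a quasi-trivial torus $Q$, and put $\Gamma=(G\times Q)/Z$. There is a cubic extension $L/k$ with $G_L=\Spin(A,\sigma)$. Let $\Gamma_1$ be the special Clifford group of $(A,\sigma)$. As $Q_L$ is quasi-trivial, the inclusion $\mu_2\subset Z_L\subset Q_L$ extends to a cocharacter of $Q_L$ defined over $L$. This cocharacter defines a homomorphism $\Gamma_1\to\Gamma_L$ that is the identity on $G_L$.

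Every class in $G(k)/R$ contains an element $g$ of a maximal $k$-torus $T$ of $G$. The torus $T_1=(T_L\times\Gm)/\mu_2$ of $\Gamma_1$ is a $\Gm$-torsor over a maximal torus of $\SO(A,\sigma)$. The latter is a Weil restriction of a torus of rank one, so $T_1$ is rational. Choose a path $\theta$ in $T_1$ ending at $g$. By Theorem~\ref{thm:spin}, there is also a path $\delta$ in $G_L$ ending at $g$. Then $\ell=\theta\delta^{-1}$ is a loop in $\Gamma_1$.

The norm of $\theta$ in the torus $(T\times Q)/Z$ is a path $\gamma$ in $\Gamma$ with $\varphi(\gamma)=N\varphi(\ell)$ and $\gamma(1)=g^3$. By Lemma~\ref{lem:loop}, $g^3\in RG(k)$.

By \cite[Th\'eor\`eme 8.1]{CT}, $T(k)/R\cong H^1(k,S')$ for a torus $S'$, and this group has finite exponent. If $\cd_3(k)\le1$, then $H^1(k,S')/3$ embeds in $H^2(k,S'[3])=0$. So $g^n\in RT(k)$ for some $n$ prime to $3$, and hence $g\in RG(k)$.
\end{proof}

\begin{example}
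For every $r$, Merkurjev \cite{Me91} constructed a field $k$ of characteristic $0$ with $\cd(k)\le2$ that carries a division algebra $D$ which is a tensor product of $r$ quaternion algebras. Let $r\ge3$ and let $\sigma$ be an orthogonal involution on $D$. The group $\Spin(D,\sigma)$ is anisotropic of type $D_{2^{r-1}}$, and $D$ has period $2$ and index $2^r$. So the results of \cite{CGP} and \cite{Ce} quoted in the introduction do not apply. By Theorem~\ref{thm:spin}, every $k$-point of this group is joined to the identity by a rational curve.
\end{example}

\end{document}
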